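\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\alp{{\boldsymbol\alpha}}\def\bet{{\boldsymbol\beta}}\def\tet{{\boldsymbol\theta}}
\def\bfa{{\mathbf a}}
\def\dbT{{\mathbb T}}\def\dbZ{{\mathbb Z}}\def\E{{\mathbb E}}\def\dbP{{\mathbb P}}
\def\calA{{\mathcal A}}\def\calG{{\mathcal G}}\def\calH{{\mathcal H}}\def\calK{{\mathcal K}}
\def\calM{{\mathcal M}}\def\calP{{\mathcal P}}\def\calS{{\mathcal S}}
\def\grB{{\mathfrak B}}\def\grE{{\mathfrak E}}\def\grf{{\mathfrak f}}
\def\grh{{\mathfrak h}}\def\grp{{\mathfrak p}}\def\grs{{\mathfrak s}}
\def\sfS{{\mathsf S}}\def\sfT{{\mathsf T}}
\def\eps{\varepsilon}\def\mes{\operatorname{mes}}\def\wid{\operatorname{wd}}
\def\le{\leqslant}\def\ge{\geqslant}\def\d{{\,{\rm d}}}

\begin{document}
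\title[Vinogradov's mean value theorem]{Vinogradov's mean value theorem\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that when $k\ge3$ and $s=\frac12k(k+1)$, Vinogradov's integral of degree $k$ satisfies $J_{s,k}(X)\ll X^s(\log\log X)^{12}$. Thus the factor $\log X$ present in the quadratic case has no counterpart in higher degree. We first bound the measure of the set of large values of a Weyl sum without loss, and then improve this bound at all heights exceeding $X^{1/2}\exp(C(\log\log X)^{12})$.
\end{abstract}
\maketitle

\section{Introduction}
The power of $X$ in Vinogradov's mean value theorem has been known for a decade, but the order of magnitude of the critical moment has not been determined in any degree above two. In this paper we find that order to within a power of $\log\log X$.

Write $e(z)=e^{2\pi iz}$, let $\oint$ denote integration over $\dbT^k=\mathbb R^k/\dbZ^k$, and put
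$$f_k(\alp;X)=\sum_{1\le x\le X}e(\alpha_1x+\ldots+\alpha_kx^k),\qquad J_{s,k}(X)=\oint|f_k(\alp;X)|^{2s}\d\alp .$$
For integral $s$, this mean value is the number of solutions in $[1,X]$ of the system $\sum_{i=1}^s(x_i^j-y_i^j)=0$ $(1\le j\le k)$. Our main estimate is proved in \S8. Throughout this introduction $X$ is large, and constants depend at most on $k$ and $s$.

\begin{theorem}\label{t1}
Suppose that $k\ge3$ and $s=\frac12k(k+1)$. Then
$$J_{s,k}(X)\ll X^{s}(\log\log X)^{12}.$$
\end{theorem}

Wooley \cite[Theorem 1.1]{W13} proved that $J_{s,k}(X)\ll_\eps X^{2s-\frac12k(k+1)+\eps}$ for $s\ge k^2-1$. The range was extended to $s\ge\frac12k(k+1)$ by Wooley \cite{W16} for $k=3$, and in general by Bourgain, Demeter and Guth \cite{BDG}, with a second proof in \cite{W19}. The circle method then removes $X^\eps$ when $s>\frac12k(k+1)$. At the critical exponent, Schippa \cite{Sch} quantified the loss for $k=3$, and Johnsrude and Lin \cite[Theorem 1.5]{JL} reduced it to $\exp(C(\log X)^{1-c})$ for every $k$. The hypothesis $k\ge3$ is needed in Theorem \ref{t1}, since $J_{3,2}(X)\asymp X^3\log X$ (see \cite{BB}).

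One expects that $J_{s,k}(X)\ll X^s$ in Theorem \ref{t1}, matching the contribution of the diagonal solutions. We have not proved this. Our second theorem confines any excess to a short range of values of $|f_k|$.

\begin{theorem}\label{t2}
Suppose that $k\ge3$, and let $\mathcal L(\lambda)$ be the measure of the set of $\alp\in\dbT^k$ with $|f_k(\alp;X)|\ge\lambda X^{1/2}$. Then for every $\lambda>0$ one has
\begin{equation}\label{1.1}
\mathcal L(\lambda)\ll\lambda^{-k(k+1)}.
\end{equation}
Moreover, there are positive numbers $c$ and $C$ such that, whenever $\exp(C(\log\log X)^{12})\le\lambda\le X^{1/2}$, one has
\begin{equation}\label{1.2}
\mathcal L(\lambda)\ll\lambda^{-k(k+1)}\exp\bigl(-c(\log\min\{\lambda,X^{1/2}/\lambda\})^{1/6}\bigr).
\end{equation}
\end{theorem}

For $k=2$, the bound \eqref{1.1} was recently obtained with arbitrary coefficients by Deng, Fan, Guo, Guo and Luo \cite{DF}. For us it is an intermediate step. It gives $J_{s,k}(X)\ll X^s+X^{2s-\frac12k(k+1)}$ for $s\ne\frac12k(k+1)$, but at the critical exponent it leaves a factor $\log X$. The substance of the paper is \eqref{1.2}.

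As in efficient congruencing, we split the sum into residue classes, though we use many primes at once. If \eqref{1.1} is nearly attained, then for most primes $q$ of a suitable size, a typical polynomial with a large sum extends from $\dbZ$ to $q^{-1}\dbZ$ so as to have large sums on most cosets of $\dbZ$. We seek to make such extensions simultaneously for primes whose product $d$ is a large power of $X$. A major arc analysis shows this to be impossible when $k\ge3$. The difficulty is to choose the extensions consistently, and we do so by an iteration. A consistent choice for $n$ primes places the extended polynomials in a very thin set. Thinness allows the extension at a further prime to be recognised even after many random changes of variable, and this in turn gives a consistent choice for $2n$ primes.

Our one deep input is $q$-adic decoupling, in the form proved in \cite{JL}. Several other ideas are borrowed. Lemma \ref{l2.4}(a) is a weighted form of refined decoupling \cite{GIOW}, and our use of Lemma \ref{l2.4}(b) follows the Kakeya estimates of \cite{GGW,JL}. Lemma \ref{l3.1} is an instance of the high-low method \cite{GMW}, and is close to \cite[\S2]{DF}. Lemma \ref{l5.3} is in the spirit of the spectral argument for codes in \cite{NS}, and the double smoothing in Lemma \ref{l6.3} resembles the regularisation of Lasry and Lions \cite{LL}.

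The paper is arranged as follows. Notation and the consequences of decoupling occupy \S2. In \S3 we show that large values are isolated, and in \S4 we deduce a monotonicity property and \eqref{1.1}. The arithmetic input is in \S5. We recognise and smooth the extensions in \S6, carry out the iteration in \S7, and prove the theorems in \S8.

\section{Preliminaries and infrastructure}
Fix $k\ge3$, and put
$$m=\tfrac12k(k+1),\qquad \sigma=2m,\qquad \kappa=m-k=\tfrac12k(k-1).$$
The letters $p$ and $q$ denote primes exceeding $k$, except in the proof of Lemma \ref{l5.2}. Implicit constants may depend on $k$ and on parameters, such as $\eps$, that have been fixed. We write $\E$ for an average, and break ties in a Borel manner whenever a choice is made. For measures, $\|\mu\|$ is the total variation and $\grh(\mu,\mu')=\int(\sqrt\mu-\sqrt{\mu'})^2$. Thus $\grh(\mu,\mu')\le\|\mu-\mu'\|$ and $\|\mu-\mu'\|^2\le2(\|\mu\|+\|\mu'\|)\grh(\mu,\mu')$, and $\grh$ is subadditive on products of probability measures.

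Put $\psi(x;\alp)=\alpha_1x+\ldots+\alpha_kx^k$. When $X\ge1$ and $b>0$, write
$$F_X(\alp)=X^{-1}\sum_{0\le x<X}e(\psi(x;\alp)),\qquad \grE(X,b)=\{\alp\in\dbT^k:|F_X(\alp)|\ge b\}.$$
Define integral triangular matrices $T_{d,r}$ and $S_{d,r}=d^{-1}T_{d,r}$ by
$$\psi(x;T_{d,r}\alp)=\psi(dx+r;\alp)-\psi(r;\alp).$$
They act on $\dbT^k$ with kernels of orders $d^m$ and $d^\kappa$, and $T_{d',s}T_{d,r}=T_{dd',r+ds}$. With $H_d=d^{-1}\dbZ^k/\dbZ^k$, one has $H_d\subseteq\ker T_{d,r}\subseteq H_{d^k}$. If $g\ge0$ and $T_{d,r}$ is at most $M$-to-one on $W$, then
\begin{equation}\label{2.1}
\int_Wg\circ T_{d,r}\le Md^{-m}\oint g.
\end{equation}
We use the operators
$$A_dg(\alp)=\E_{0\le r<d}\,g(T_{d,r}\alp),\qquad B_dg(\alp)=\E_{0\le r<d}\,e(\psi(r;\alp))g(T_{d,r}\alp).$$
These satisfy $A_dA_{d'}=A_{dd'}$ and $B_dB_{d'}=B_{dd'}$. The function $A_dg$ is $H_d$-invariant, and
\begin{equation}\label{2.2}
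|F_X-B_dF_{X/d}|\le d/X.
\end{equation}
A \emph{circle} is a coset of $\dbT\times\{0\}^{k-1}$. Let $L_d$ be the subgroup generated by $(1/d,0,\ldots,0)$, and let $\Pi_d$ denote averaging over $L_d$.

\begin{lemma}\label{l2.1}
Suppose that $R\in\dbT^k$ has order $q^j$, with $j>a\ge1$. Then the integers $r$ with $T_{q^a,r}R=0$ lie in fewer than $k$ classes modulo $q$. If $j=a+1$, then $T_{q^a,r}R\in L_q$ for all $r$.
\end{lemma}

\begin{proof}
The first coordinate of $T_{q^a,r}R$ is $q^{a-j}\psi'(r;q^jR)$, and the polynomial here is non-zero modulo $q$. The other coordinates lie in $q^{2a-j}\dbZ$.
\end{proof}

We recall from \cite[Theorems 1.3 and 2.4]{ACK} the convergence of the singular integral and singular series of degree $l\ge2$, formed with $\lambda$th powers. The integral converges for $\lambda>\frac12l(l+1)+1$. The series converges for $\lambda>\frac12l(l+1)+2$ when $l\ge3$, and, by the evaluation of Gauss sums, for $\lambda>6$ when $l=2$.

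\begin{lemma}\label{l2.2}
If $|g|\le t$, then every coset of $H_d$ contains $O(t^{\sigma-2})$ points at which $|B_dg|\ge1$, uniformly in $d$.
\end{lemma}

\begin{proof}
For $R\in H_d$ one has $B_dg(\alp+R)=\E_r\phi_re(\psi(r;R))$, with $|\phi_r|\le t$. Since $\sigma-2$ is even, orthogonality shows that the $(\sigma-2)$th moment over $R$ is largest when $\phi_r=t$ for all $r$. It is then at most $t^{\sigma-2}$ times the singular series, which converges because $\sigma-2>m+2$.
\end{proof}

\begin{lemma}\label{l2.3}
Let $2\le l\le k$, $d=q^a$ and $\gamma(r)=(r,\ldots,r^l)$. For $0\le r<d$, let $g_r$ be a function on $(\dbZ/d^l\dbZ)^l$ with spectrum in $\gamma(r)+\sum_{j=1}^ld^j\gamma^{(j)}(r)\dbZ$. Then for each $\eps>0$, there is a number $C=C(k,\eps)$ such that
$$\Bigl\|\sum_rg_r\Bigr\|_{l(l+1)}\le q^{C+a\eps}\Bigl(\sum_r\|g_r\|_{l(l+1)}^2\Bigr)^{1/2}.$$
\end{lemma}

\begin{proof}
This is \cite[Theorem 6.1]{JL}, applied to $\dbZ_q^l$-invariant functions supported on $d^{-l}\dbZ_q^l$. For $1/\eps\in\mathbb N$, the constant there is $\exp(10^4(\log q)\eps^{-4l\log l}l^{10l^2})d^\eps$.
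\end{proof}

\begin{lemma}\label{l2.4}
For each $\eps>0$ there is a number $C=C(k,\eps)$ with the following property. Let $D$ and $u$ be powers of $q$, and put $\Xi=q^CD^\eps$.
\begin{enumerate}
\item[(a)] If $w$ is positive, and bounded away from $0$ and $\infty$, then
$$\oint|B_Dg|^\sigma(A_Dw)^{1-m}\le\Xi D^{-m}\oint|g|^\sigma w^{1-m}.$$
\item[(b)] If $\Pi_ug=0$, then $\oint|A_Dg|^{2\kappa}\le\Xi u^{3\kappa}D^{-\kappa}\oint|g|^{2\kappa}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $d=q^a$, with $a=a(k,\eps)$ so large that the constant in Lemma \ref{l2.3} may be replaced by $d^{\eps/\sigma}$.

(a) H\"older's inequality gives the estimate with constant $1$ in place of $\Xi D^{-m}$. If $D=d$ and $w$ is $H_{d^k}$-invariant, it holds with constant $d^{\eps-m}$. Indeed, on a coset of $H_{d^k}$ each function $w_r=w\circ T_{d,r}$ is constant, and Lemma \ref{l2.3} applies to the terms $g_r$ of $B_dg$. On this coset, therefore,
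$$\|B_dg\|_\sigma^\sigma\le d^{\eps-m}\bigl(\E_r\|g_r\|_\sigma^2\bigr)^m\le d^{\eps-m}\E_r\bigl(\|g_r\|_\sigma^\sigma w_r^{1-m}\bigr)(\E_rw_r)^{m-1}.$$
In general we may suppose that $D=d^jd_0$ with $d^k\le d_0<d^{k+1}$. We use the second estimate $j$ times, the weights $A_{d^id_0}w$ being $H_{d^k}$-invariant, and the first estimate once.

(b) We may suppose that $D=d^jd_0$ with $u\le d_0<ud$. At the cost of a factor $(ud^k)^{2\kappa}$, we may also suppose that the first coordinates $z_1$ of the frequencies of $g$ lie in one class modulo $ud^k$. Then $q^t\|z_1$ for some fixed $q^t<u$. Hence $A_{d_0}g(\alp)=g_0(d_0q^t\alp)$, where the frequencies of $g_0$ have $z_1\equiv c\pmod{d^k}$ for some $c$ prime to $q$. The frequencies of $g_0\circ T_{d,r}$ have the form $d\mathbf z'$, where $z_1'=z_1$ and, for $1\le i<k$,
$$\frac{z'_{i+1}}{(i+1)c}\equiv r^i+\sum_{h\ge1}\frac{z_{h+1}}{c(h+1)!}\,d^h\frac{{\rm d}^hr^i}{{\rm d}r^h}\pmod{d^{k-1}}.$$
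Lemma \ref{l2.3} with $l=k-1$, applied in the last $k-1$ variables, gives $\oint|A_dg_0|^{2\kappa}\le d^{\eps-\kappa}\oint|g_0|^{2\kappa}$. Since $A_dg_0(\alp)=g_1(d\alp)$ with $g_1$ of the same type as $g_0$, this step may be made $j$ times.
\end{proof}

\section{The isolation of large values}
In this section and the next we write $K=b^2X$, and suppose that $0<b\le2$ and that $\calA\ge1$ satisfies
\begin{equation}\label{3.1}
\mes\grE(Y,b')\le\calA(b'^2Y)^{-m}\qquad(1\le Y\le X,\ b'>0).
\end{equation}
No constant will depend on $\calA$, $X$ or $b$.

\begin{lemma}\label{l3.1}
Let $u$ be a power of $q$. When $1\le Y\le X$ and $\lambda\ge4$, the set on which $Y\Pi_u|F_Y|^2\ge\lambda$ has measure $O(\calA\lambda^{-m}u^{-1})$.
\end{lemma}

\begin{proof}
Put $Q_u=Y\Pi_u|F_Y|^2$, so that $Q_u\le2$ for $u\ge Y$. For $u<Y$ one has
$$Q_u-Q_{uq}=Y^{-1}\sum_{0\le r<u}((1-\Pi_q)h_r)\circ T_{u,r},$$
where $h_r$ is the squared modulus of a Weyl sum of length at most $\lceil Y/u\rceil$. By \eqref{3.1}, one has $\|h_r\|_{m,\infty}\ll\calA^{1/m}Y/u$. Whatever the functions $h_r$, the frequencies of the $r$th term begin $(uz_1,2ruz_1+u^2z_2)$ with $q\nmid z_1$, and these determine $r$. The map $(h_r)\mapsto\E_r((1-\Pi_q)h_r)\circ T_{u,r}$ therefore has norm at most $u^{-1/2}$ on $L^2$, and at most $2$ on $L^\infty$. Real interpolation gives $\|Q_u-Q_{uq}\|_{m,\infty}\ll(\calA/u)^{1/m}$. Since $L^{m,\infty}$ is normable, we may sum over $u,uq,uq^2,\ldots$ to finish the proof.
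\end{proof}

Define $\theta(a)$ to be the infimum of the numbers $\theta\ge0$ for which there exists $\delta>0$ with the following property. Whenever $q$ is large and $K\ge q^{1/\delta}$, one can remove from $\grE(X,b)$ a set of measure at most $q^{-\delta}\calA K^{-m}$ so as to leave at most $q^\theta$ points in each coset of $H_{q^a}$. We call sets of such measure \emph{negligible}. Plainly $\theta(a)\le ka$.

\begin{lemma}\label{l3.2}
One has $\theta(a)/a\to0$ as $a\to\infty$.
\end{lemma}

\begin{proof}
Fix $0<\eta<1$, let $a$ be large, and put $D=q^a$ and $Y=X/D$. Suppose that $K\ge D^3$. By \eqref{2.2}, one has $|B_DF_Y|\ge\frac78b$ on $\grE(X,b)$. We show that, outside a negligible set, the values of $F_Y$ exceeding $D^\eta b$ in modulus contribute at most $b/2$ to $B_DF_Y$. Lemma \ref{l2.2} then gives $\theta(a)\le\sigma\eta a$, which suffices.

The part of $F_Y$ exceeding $Db$ has $L^1$ norm $O(\calA bD^{1-m}K^{-m})$, so Markov's inequality disposes of it. There remain $O(\log D)$ sets $U=\{tb<|F_Y|\le2tb\}$, with $D^\eta\le t\le D$. Each has measure at most $\mathcal U=\calA(t^2K/D)^{-m}$, and it is enough to show that $|B_D(F_Y1_U)|\le2b/(\log D)^2$ outside a negligible set.

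Put $u=q^{\lfloor\eta a/(4\kappa)\rfloor}$ and $\rho=u^{-1/(2m)}$. We apply Lemma \ref{l2.4} with $\eps$ small in terms of $\eta$. As $a$ is large, $\Xi$ is then as small a power of $u$ as we please. Let $U_1$ be the part of $U$ on which $\Pi_u1_U>\rho$. Lemma \ref{l3.1} gives $\mes U_1\ll u^{-1/2}\mathcal U$, and so Lemma \ref{l2.4}(a) with $w=1$ yields
$$\oint|B_D(F_Y1_{U_1})|^\sigma\ll\Xi u^{-1/2}b^\sigma\calA K^{-m}.$$
This is acceptable. Put $U_2=U\setminus U_1$, $g=F_Y1_{U_2}$ and $Z=\{A_D1_{U_2}>2\rho\}$. Taking $w=1_{U_2}+\rho$, we obtain the acceptable bound
$$\int_{\dbT^k\setminus Z}|B_Dg|^\sigma\ll\Xi\rho^{m-1}b^\sigma\calA K^{-m}.$$
Since $\Pi_u1_{U_2}\le\rho$ everywhere, Lemma \ref{l2.4}(b) applied to $(1-\Pi_u)1_{U_2}$ gives $\mes Z\ll\Xi u^{4\kappa}D^{-\kappa}\mathcal U$. The set $Z$ is a union of cosets of $H_D$. By Lemma \ref{l2.2}, the part of it on which $|B_Dg|\ge b/(\log D)^2$ has measure
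$$\ll D^{-k}(t\log^2D)^{\sigma-2}\mes Z\ll\Xi u^{4\kappa}t^{-2}(\log D)^{2\sigma}\calA K^{-m}.$$
As $u^{4\kappa}t^{-2}\le D^{-\eta}$, this too is negligible.
\end{proof}

Decoupling says nothing for a single large prime, but the last lemma improves itself.

\begin{lemma}\label{l3.3}
One has $\theta(a)=0$ for every $a\ge1$.
\end{lemma}

\begin{proof}
Put $D=q^a$, and take $\theta>\theta(ka)$ and $t=q^\varsigma$ with $\varsigma>\theta/(\sigma-1)$. After removing a negligible set from $\grE(X,b)$, each $T_{D,r}$ is at most $q^\theta$-to-one on the remainder. Let $g$ be the part of $F_{X/D}$ exceeding $tb$ in modulus. By \eqref{2.1} and \eqref{3.1}, the integral of $A_D|g|$ over the remainder is $O(q^\theta t^{1-\sigma}b\calA K^{-m})$. We may therefore remove the points with $A_D|g|>b/4$. At those left, $|B_D(F_{X/D}-g)|\ge b/2$, and Lemma \ref{l2.2} gives
\begin{equation}\label{3.2}
\theta(a)\le\frac{\sigma-2}{\sigma-1}\,\theta(ka).
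\end{equation}

We may also arrange that each coset of $H_{q^j}$ retains at most $q^{\theta(j)+1}$ points, for $j\le a$. When $R\in H_D$ has order $q^j$, Hua's estimate gives $\E_re(\psi(r;R))\ll q^{-j/k}$. Consider the functions $r\mapsto e(\psi(r;R))$ attached to the points left in a coset of $H_D$. By Lemma \ref{l3.2}, their Gram matrix has absolute row sums $O(q^C)$, with $C$ independent of $a$. Bessel's inequality shows that there are $O(q^Ct^2)$ such points, whence
$$\theta(a)\le\frac2{\sigma-1}\,\theta(ka)+C.$$
Since $\theta(k^ja)\le k^{j+1}a$ and $2k<\sigma-1$, iteration shows that $\theta$ is bounded. Iterating \eqref{3.2} now shows that it vanishes.
\end{proof}

\section{A monotonicity property}
Let $\Omega=\dbT^k\times[0,1)\times\widehat\dbZ$. For $\omega=(\alp,x,t)\in\Omega$, let $r$ be the least non-negative residue of $t$ modulo $d$, and put
$$\sfS_d\omega=\Bigl(S_{d,r}\alp,\frac{x+r}d,\frac{t-r}d\Bigr),\qquad[d]\omega=(d\alp,x,t),\qquad\sfT_d=\sfS_d[d].$$
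All of these maps commute, and $\sfS_d\sfS_{d'}=\sfS_{dd'}$. Here $t$ selects residue classes, and $x$ records those already selected. Our measures on $\Omega$ will always be products of a measure on $\dbT^k\times[0,1)$ with Haar measure in $t$. The image under $\sfT_d$ of such a measure is again of this type.

Regard $b$ as fixed, and define
$$v_X=(b^{-2}|F_X|^2-1)_+,\qquad\nu_X=K^mv_X(\alp)^2\d\alp\d x\d t,\qquad V(X)=\|\nu_X\|.$$
Since $\sigma>8$, it follows from \eqref{3.1} that
\begin{equation}\label{4.1}
\int_{\grE(X,b)}(1+v_X)^4\ll\calA K^{-m}.
\end{equation}

\begin{lemma}\label{l4.1}
There is a number $\delta>0$ such that, whenever $q$ is large and $q\le K^\delta$,
$$0\le\grh(\sfT_q\nu_X,\nu_{X/q})\le V(X/q)-V(X)+O(\calA q^{-\delta}).$$
\end{lemma}

\begin{proof}
By Lemma \ref{l3.3}, the removal of a negligible set from $\grE(X,b)$ leaves a set $\grE'$ with at most $M=q^{1/10}$ points in each coset of $H_{q^k}$. Put $W=\grE'+H_q$ and $v'=v_{X/q}$, and write
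$$w(\alp)^2=\sum_{R\in H_q}(v_X^21_{\grE'})(\alp+R),\qquad\int^*=K^mq^{-k}\int_W.$$
By \eqref{4.1} and \eqref{2.1}, for a suitably small $\delta>0$,
$$\int^*w^2=V(X)+O(\calA q^{-\delta}),\qquad\int^*1\le\calA,\qquad\int^*A_q(v'^2)\ll M\calA.$$
By \eqref{2.2}, Weil's bound and Bessel's inequality, the sum of $|F_X|^2$ over $\grE'\cap(\alp+H_q)$ is at most $(1+O(Mq^{-1/2}))A_q|F_{X/q}|^2(\alp)$. Hence $1+w\le(1+O(Mq^{-1/2}))(1+A_qv')$ on $W$, and so
$$\int^*w\,\E_rv'\circ T_{q,r}\ge V(X)-O(\calA q^{-\delta}).$$
For $\alp\in W$, Lemma \ref{l2.1} shows that the fibre of $T_{q,r}|_W$ through $\alp$ is exactly $\alp+H_q$, except for at most $kM$ values of $r$. By Cauchy's inequality, the exceptional pairs $(\alp,r)$ contribute $O(\calA Mq^{-1/2})$ to the last integral. For the other pairs, the density of $\sfT_q\nu_X$ at $(T_{q,r}\alp,x)$, with $\lfloor qx\rfloor=r$, is at least $(K/q)^mw(\alp)^2$. After a change of variable, their contribution is therefore at most $\int\sqrt{\sfT_q\nu_X}\sqrt{\nu_{X/q}}$. The lemma follows on expanding $\grh$.
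\end{proof}

We may suppose that $\delta\le\frac12$. Let $K_1$ be large, and suppose that $K>K_1$. Apply the lemma repeatedly, each time with a prime between $\frac12K^\delta$ and $K^\delta$ for the current value of $K$. We reach a length $X'\le X$ with
\begin{equation}\label{4.2}
K_1^{1/2}\le b^2X'\le K_1\quad\text{and}\quad V(X)\le V(X')+O(\calA K_1^{-\delta^2}).
\end{equation}

\begin{lemma}\label{l4.2}
The bound \eqref{3.1} holds with $\calA$ depending only on $k$.
\end{lemma}

\begin{proof}
For given $X$, let $\calA\ge1$ be least in \eqref{3.1}. It is finite, since $|F_Y|\le2$. The elementary bound $\oint|F_{X'}|^4\ll X'^{-2}$ shows that $V(X')\ll K_1^m$ when $b^2X'\le K_1$. Also $(b^2Y)^m\mes\grE(Y,2b)\le V(Y)$. Applying \eqref{4.2} for every $b$ and every length $Y\le X$, we find that $\calA\ll K_1^m+\calA K_1^{-\delta^2}$. We now take $K_1$ to be a large constant.
\end{proof}

We also need continuity in the length. If $K\ge1$, $X^{-1}\le\eps\le\frac12$ and $|X'-X|\le\eps X$, then
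\begin{equation}\label{4.3}
\|\nu_X-\nu_{X'}\|\ll\eps^{1/2},
\end{equation}
uniformly in $\eps$. Indeed, $XF_X-X'F_{X'}$ is a translated Weyl sum of length $O(\eps X)$. By Lemma \ref{l4.2}, the $L^4$ norm of $F_X-F_{X'}$ on $\grE(X,b)\cup\grE(X',b)$ is $O(\eps^{1/2}bK^{-m/4})$. The claim follows from \eqref{4.1} and H\"older's inequality.

\section{Auxiliary estimates for mean squares}
Throughout \S\S5--7 we take $X$ to be a large integer, and $P=\exp\Lambda$ with
\begin{equation}\label{5.1}
C_*(\log\log X)^6\le\Lambda\le(\log X)^{1/2},
\end{equation}
where $C_*=C_*(k)$ is large. We fix a set $\calP$ of at least $P^{1-1/(9k)}$ primes in $[P,2P]$. Averages over $p$ or $q$ are taken over $\calP$.

Put $G_d(\bet)=X\E_{0\le r<d}|F_X(S_{d,r}\bet)|^2-1$. Then $G_d=2\operatorname{Re}\sum_{1\le h<X}W_h$, where
$$W_h(\bet)=\frac1{dX}\sum_{0\le y<d(X-h)}e(\varphi_h(y;\bet)),\qquad\varphi_h(y;\bet)=\frac{\psi(y+dh;\bet)-\psi(y;\bet)}d.$$

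\begin{lemma}\label{l5.1}
If $d\le X$, then the circles on which $\int_0^1|G_d|^2\d\beta_1>2/d$ form a set of measure $O(X^{\eps-1})$.
\end{lemma}

\begin{proof}
The integral equals $2\sum_h|W_h|^2$. On expanding, the terms with $y=y'$ contribute at most $1/d$. The others have frequencies $2h(y-y')$ and $3h(y-y')(y+y'+dh)$ in $\beta_2$ and $\beta_3$, and each such pair arises from $O(X^\eps)$ triples $(h,y,y')$. Their sum thus has mean square $O(X^{\eps-1}d^{-2})$.
\end{proof}

\begin{lemma}\label{l5.2}
There are numbers $C_0\ge1$ and $\eps_0>0$ such that, when $X^{C_0}\le d\le X^{3C_0}$, the set on which $|G_d|\ge X^{-\eps_0}$ has measure $O(d^{-\kappa}X^{-1/4})$.
\end{lemma}

\begin{proof}
On this set, $|W_h|\ge X^{-2}$ for some $h$. The coefficient of $y^{j-1}$ in $\varphi_h$ is
\begin{equation}\label{5.2}
h\sum_{i\ge j}\binom i{j-1}(dh)^{i-j}\beta_i.
\end{equation}
By the inverse form of Weyl's inequality \cite[Proposition 4.3]{GT}, some positive integer of size $X^{O(1)}$ multiplies these coefficients to within $X^{O(1)}d^{1-j}$ of integers, for $2\le j\le k$. Descending from $j=k$, we find that
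$$\beta_j=a_j/q+\theta_jd^{1-j}\quad(2\le j\le k),\qquad(q,a_2,\ldots,a_k)=1,\qquad q,|\theta_j|\le X^{O(1)}.$$
These exponents do not depend on $C_0$. Put $a_1=\theta_1=0$. When $C_0$ is large, we have $W_h=e(\beta_1h)S_hI_h+O(X^{-2})$, where
$$S_h=\frac1q\sum_{y=1}^qe(\varphi_h(y;\bfa)/q),\qquad I_h=\frac1X\int_0^{X-h}e(\psi(y+h;\tet)-\psi(y;\tet))\d y.$$
For $g|q$, put $\Sigma_{q,g}=\sum_{(h,q)=g}e(\beta_1h)S_hI_h$. Then $|\Sigma_{q,g}|\ge X^{-2\eps_0}$ for some $g$. Let $\|\cdot\|_\lambda$ refer to summation over $\bfa$ and integration over $\beta_1$ and $|\theta_j|\le X^{O(1)}$. The pair $(q,g)$ contributes at most $d^{-\kappa}X^{2\lambda\eps_0}\|\Sigma_{q,g}\|_\lambda^\lambda$ to the measure, for any $\lambda>0$.

Suppose that the singular series and integral of degree $k-1$ converge with exponent $\lambda$. The map \eqref{5.2}, for $j\ge2$, is $h$ times an integral triangular map of determinant $k!$. Hence
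$$\int|I_h|^\lambda\d\tet\ll h^{1-k}X^{-\kappa},\qquad\sum_\bfa|S_h|^\lambda\ll g^{k-1}\grs(q/g).$$
Here $\grs(n)$ is the sum of the terms of the singular series whose moduli $n'$ satisfy $n'|n$ and $n|k!n'$, so that $\sum\grs(n)<\infty$. The Hausdorff--Young inequality in $\beta_1$, followed by Minkowski's inequality, gives
\begin{equation}\label{5.3}
\|\Sigma_{q,g}\|_\lambda^\lambda\ll X^{-\kappa}\grs(q/g)\Bigl(\sum_{n\le X/g}n^{-(k-1)/(\lambda-1)}\Bigr)^{\lambda-1}\ll X^{\lambda-m}g^{k-\lambda}\grs(q/g).
\end{equation}
When $k\ge4$ we take $\lambda=m-\frac12$. The sum over $q$ and $g$ is $O(X^{-1/2})$, which suffices.

Let $k=3$. Taking $\lambda=6+\eps$ in \eqref{5.3}, the sum over $g>X^{1/5}$ is $O(X^{\eps-2/5})$. Since $S_h\ll(g/q)^{1/2}$, we may assume that $q\le X^{2+5\eps_0}$. For $g\le X^{1/5}$ we take $\lambda=4$. Comparison with the exponent $4+\eps$ gives $\int|I_h|^4\d\tet\ll h^{-2}X^{\eps-3}$, whence
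$$\|\Sigma_{q,g}\|_4^4\ll X^{\eps-3}\sum_{\substack{h_1+h_2=h_3+h_4\\(h_i,q)=g}}\frac{|\Upsilon(q)|}{(h_1h_2h_3h_4)^{1/2}},\qquad\Upsilon(q)=\sum_\bfa S_{h_1}S_{h_2}\overline{S_{h_3}S_{h_4}}.$$
The function $\Upsilon$ is multiplicative. Write $q=q_1q_2$, with $q_1$ the largest divisor prime to $6dg$. There are $O(X^\eps)$ choices for $q_2$, and $\Upsilon(q_2)\ll g^2$. Modulo $q_1$, the substitution $z=y+dh/2$ gives $\varphi_h=h(2a_2z+3a_3z^2)+a_3d^2h^3/4$. Thus the sum $S_h$ to this modulus vanishes unless $(a_3,q_1)=1$, in which case it equals
$$\epsilon_{q_1}q_1^{-1/2}\Bigl(\frac{3a_3h}{q_1}\Bigr)e\bigl((\overline4a_3d^2h^3-\overline{3a_3}a_2^2h)/q_1\bigr),\qquad|\epsilon_{q_1}|=1.$$
Summation over $a_3$ produces a Ramanujan sum, and so $|\Upsilon(q_1)|\le(q_1,R)/q_1$, where $R=h_1^3+h_2^3-h_3^3-h_4^3$. If $R\ne0$, the sum over $q_1$ is $O(X^\eps)$, and the weighted sum over the $h_i$ is $O(X)$. If $R=0$, then $\{h_1,h_2\}=\{h_3,h_4\}$, and these two sums are $O(X^{2+5\eps_0})$ and $O(X^\eps)$. The total over $q$ and $g\le X^{1/5}$ is therefore $O(X^{5\eps_0+\eps-2/5})$, which suffices when $\eps_0$ is small.
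\end{proof}

Put $\eta=1/(60C_0(\kappa+1))$. When $d$ is a product of $n\ge1$ distinct primes of $\calP$, let $\grB_d$ be the set of $\bet$ such that
$$|G_{d_1}(S_{d/d_1,r}\bet)|\ge2^{-n}$$
for some $d_1|d$ having at least $(1-\eta)n$ prime factors, and some $0\le r<d/d_1$. For functions on $\dbZ/d\dbZ$, let $E_{d_1}$ denote averaging over the subgroup of order $d_1$.

\begin{lemma}\label{l5.3}
Let $v$ be a non-zero function on $\dbZ/d\dbZ$, supported on those $0\le r<d$ with $X|F_X(S_{d,r}\bet)|^2\ge4$. If $\sum_{p|d}\|v-E_pv\|_2^2\le\frac14\eta n\|v\|_2^2$, then $\bet\in\grB_d$.
\end{lemma}

\begin{proof}
Write $v=\sum_{g|d}v_g$, where $v_g$ involves the characters $e(\xi r/d)$ with $(\xi,d)=g$. Then $E_pv_g$ is $v_g$ when $p|g$, and is $0$ otherwise. Let $u$ be the sum of those $v_g$ for which $g$ has at least $(1-\eta/2)n$ prime factors. The hypothesis gives $\|u\|_2^2\ge\frac12\|v\|_2^2$. Put $H(r)=X|F_X(S_{d,r}\bet)|^2$. Since $H\ge0$ and $\langle u,v\rangle=\|u\|_2^2$, Cauchy's inequality shows that
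$$\E H|u|^2\ge4\|u\|_2^4/\|v\|_2^2\ge2\|u\|_2^2.$$
On the other hand, each product $v_g\overline{v_{g'}}$ occurring in $|u|^2$ is fixed by $E_{d_1}$, where $d_1=(g,g')$ has at least $(1-\eta)n$ prime factors. Moreover $E_{d_1}H(r)-1=G_{d_1}(S_{d/d_1,r_0}\bet)$, where $r_0$ is the residue of $r$ modulo $d/d_1$. If $\bet\notin\grB_d$, then $\E(H-1)|u|^2<2^{-n}(\sum\|v_g\|_2)^2\le\|u\|_2^2$, the sum being over the terms of $u$. This is a contradiction.
\end{proof}

Define the \emph{width} $\wid(\calG)$ of a set $\calG\subseteq\dbT^k$ as follows. Intersect $\calG$ with a circle, take the $X^{-3}$-neighbourhood within that circle, and take the supremum of its measure over all circles. Width is subadditive, and
\begin{equation}\label{5.4}
\wid(T_{d,r}\calG)\le d^m\wid(\calG),\quad\wid(T_{d,r}^{-1}\calG)\le d\wid(\calG),\quad\wid(S_{d,r}^{-1}\calG)\le\wid(\calG).
\end{equation}

\begin{lemma}\label{l5.4}
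If $d\le X^\eta$, then $\grB_d$ is the union of a set of width at most $P^{-n/2}$ and a set of measure at most $d^{-\kappa}X^{-1/6}$. If $n=\lceil2C_0(\log X)/\Lambda\rceil$, then $\mes\grB_d\le d^{-\kappa}X^{-1/6}$.
\end{lemma}

\begin{proof}
In both cases $2^n\le X^{O(1/\Lambda)}$. In the first, the exceptional circles of Lemma \ref{l5.1} contribute measure $O(2^ndX^{\eps-1})$. Since $\partial G_{d_1}/\partial\beta_1\ll X^2$, the rest of the set $\{|G_{d_1}|\ge2^{-n}\}$ has width $O(4^n/d_1)$. Summing over $d_1$ and $r$ gives width $O(8^ndP^{-2(1-\eta)n})$, which is acceptable. In the second case, Lemma \ref{l5.2} applies to each $d_1$, and $(d/d_1)^{\kappa+1}\le X^{1/20}$.
\end{proof}

\section{Recognising and smoothing lifts}
A \emph{$d$-lift} of $\omega=(\alp,x,t)$ is an element of $\sfS_d^{-1}\omega$. It is determined by its first coordinate, which is one of the $d^\kappa$ solutions $\bet$ of $S_{d,\lfloor dx\rfloor}\bet=\alp$. In particular, $[q]\omega$ is a $q$-lift of $\sfT_q\omega$. The map $\sfT_g$ carries $d$-lifts of $\omega$ to $d$-lifts of $\sfT_g\omega$. Since two $d$-lifts differ by an element of $H_{d^k}$, it does so bijectively when $(g,d)=1$. For the same reason, when $d$ is squarefree, the map $\widetilde\omega\mapsto(\sfS_{d/p}\widetilde\omega)_{p|d}$ identifies $d$-lifts with families of $p$-lifts.

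A \emph{state} of length $l$ is a tuple $z=(\omega;(p_1,\xi_1),\ldots,(p_l,\xi_l))$, where $p_i\in\calP$ and $\xi_i$ is a $p_i$-lift of $\omega$. The maps $\sfT_g$ act on states componentwise. We write $z=(y,t)$, where $y$ consists of $\alp$, $x$, the primes, and the first coordinates of the lifts. The effect of $\sfT_g$ on $y$ depends only on the residue $r$ of $t$ modulo $g$, and we denote it by $\sfT_{g,r}$. As before, all measures on states are products with Haar measure in $t$.

Suppose that the last $n$ primes of $z$ are distinct, with product $d$. Their lifts combine to give a $d$-lift $\widetilde\omega=(\bet,x',t')$, and we call $(d,\bet)$ the \emph{$n$-summary} of $z$. Applying $\sfT_g$ to $z$ replaces $\bet$ by $T_{g,r}\bet$, where $r$ is the residue of $t'=\lfloor dx\rfloor+dt$ modulo $g$. The $0$-summary is $(1,\alp)$.

Let $\calM=\{q^a:q\in\calP,\ 1\le a<k\}$, and let $\calM_q$ consist of the elements prime to $q$. Write $\calG^{[j]}$ for the set of points reached from $\calG$ in at most $j$ steps, each of which passes to an image or preimage under some $T_{\gamma,r}$ with $\gamma\in\calM$ and $0\le r<\gamma$. By \eqref{5.4},
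\begin{equation}\label{6.1}
\wid(\calG^{[j]})\le P^{C_1j}\wid(\calG),\qquad C_1=2k(m+2).
\end{equation}

Fix absolutely continuous probability measures $\lambda_0,\ldots,\lambda_{k-1}$ on $\Omega$. Let $N$ be an integer with $\Lambda\le N\le\log X$, and let $\Delta\ge\Lambda^{-1/3}$. An \emph{$(N,\Delta)$-tower} is a family of measures $\mu_0,\ldots,\mu_{k-1}$ on the states of some length $l$, with the following properties.
\begin{enumerate}
\item[(T1)] The image of $\mu_a$ on forgetting the lifts is at most the product of $\lambda_a$ and the uniform probability measure on $\calP^l$.
\item[(T2)] One has $\E_q\|\sfT_{q^a}\mu_0-\mu_a\|\le\Delta$ for $1\le a<k$.
\item[(T3)] There are an integer $0\le n\le16C_1N$ and sets $\calG_d$ of width at most $P^{-7C_1N}$ such that, for each $\mu_a$, almost every state has an $n$-summary with $\bet\in\calG_d$.
\end{enumerate}

\begin{lemma}\label{l6.1}
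Let $\grf\ge0$ be integrable on $\dbT^k$, and vanish outside a set of width at most $1/P$. Then there are sets $\calH_q$, with at most $P^{1/(4k)}$ points in each coset of $L_q$, such that
$$\E_q\int_{\dbT^k\setminus\calH_q}\grf\ll P^{-1/(8k)}\oint\grf.$$
\end{lemma}

\begin{proof}
Let $\calH_q$ consist of the $\lfloor P^{1/(4k)}\rfloor$ points of each coset at which $\grf$ is largest, and work on one circle. Let $\phi$ be a tent function supported in $(-X^{-3},X^{-3})$, with $\int\phi^2=1$, and put $v=(\grf*\phi^2)^{1/2}$. By the choice of $\calH_q$ and Cauchy's inequality,
$$\lfloor P^{1/(4k)}\rfloor\int_{\calH_q^c}\grf\le\sum_{a=1}^q\int\sqrt{\grf(u)\grf(u+a/q)}\d u\le\sum_{a=1}^q\int v(u)v(u+a/q)\d u=q\sum_{q|h}|\widehat v(h)|^2.$$
The bound on the width gives $|\widehat v(0)|^2\le P^{-1}\int\grf$. Also $\int|v'|^2\ll X^6\int\grf$, so that $\sum_{h\ne0}\log(2|h|)|\widehat v(h)|^2\ll(\log X)\int\grf$. A non-zero integer $h$ has at most $\log(2|h|)$ divisors in $\calP$. The right hand side above is therefore $O(P^{1/(9k)}(\log X)\int\grf)$ on average over $q$, and the lemma follows from \eqref{5.1}.
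\end{proof}

By a \emph{random product of intensity $N$} from a finite set, we mean the product of a Poisson number, of mean $N$, of independent uniform elements of the set. Put $\tau=P^{-1/(16k)}$. The next lemma says that the lift $[q]\omega$ can be recognised after a long random change of variable. It is essential that the error probability $\tau$ is far smaller than $\Delta$.

\begin{lemma}\label{l6.2}
Given an $(N,\Delta)$-tower, there are rules $c_q$, assigning to each state a $q$-lift of its point $\omega$, and sets $Z_q$ with $\E_q\mu_0(Z_q)\ll\Delta$, such that for $z\notin Z_q$ one has
$$\dbP\bigl(c_q(\sfT_g\sfT_qz)\ne\sfT_g[q]\omega\bigr)\le\tau.$$
Here $g$ is a random product of intensity $2N$ from $\calM_q$.
\end{lemma}

\begin{proof}
Summaries are taken with the integer $n$ of (T3). A random product of intensity $2N$ has more than $6N$ factors with probability at most $e^{-N}\le1/P$. Apply to $\mu_1+\ldots+\mu_{k-1}$ a random product of intensity $2N$ from $\calM$, discard the products with more than $6N$ factors, and let $\grf_d(\bet)$ be the density of the resulting summary. By \eqref{6.1}, Lemma \ref{l6.1} applies to each $\grf_d$. It gives sets $\calH_{q,d}$ such that $\epsilon_q=\sum_d\int_{\calH_{q,d}^c}\grf_d$ satisfies $\E_q\epsilon_q\ll\tau^2$.

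Fix $q$. For $1\le a<k$ there is a function $0\le w_a\le1$, depending only on $y$ and on $t$ modulo $q^a$, such that
$$\sfT_{q^a}(w_a\mu_0)\le\mu_a,\qquad\int(1-w_a)\d\mu_0\le\|\sfT_{q^a}\mu_0-\mu_a\|.$$
Let $\mu'$ be the restriction of $\mu_0$ to those $y$ for which $q\nmid d$ and $\E_tw_a\ge\frac12$ for all $a$. By (T2), the mass discarded is $O(\Delta)$ on average over $q$. Take $z$ according to $\mu'$ and $g$ as in the statement, and let $\dbP'$ denote the joint measure. Let $(d,\bet)$ be the summary of $\sfT_gz$, with density $\rho_d(\bet)$. The summary of $\sfT_{q^a}\sfT_gz$ is $(d,T_{q^a,r}\bet)$. Given $y$, $g$ and $t$ modulo $g$, which together determine $\bet$, the residues of $t$ and $r$ modulo $q^a$ are each uniform.

Extend $\rho_d$ to finite sets by summation, and put $M=P^{1/(2k)}$. Call $\bet$ \emph{$a$-light} if
$$\rho_d(\bet+H_{q^a})<M^{-1}\rho_d(\bet+H_{q^{a+1}}).$$
For products of at most $6N$ factors, the law of $g$ is at most twice the law of the product from $\calM$. Hence
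$$\tfrac12\dbP'(\text{$a$-light})\le\int_{\text{$a$-light}}w_a\d\dbP'\le\dbP'(\text{$a$-light},\ T_{q^a,r}\bet\in\calH_{q,d})+2\epsilon_q+P^{-1}.$$
Consider a coset of $H_{q^{a+1}}$, of mass $\varrho$, and push its $a$-light part forward by $T_{q^a,r}$. By Lemma \ref{l2.1}, the image lies in a coset of $L_q$, and the sum of the squares of its point masses has average at most $\varrho^2(1/M+k/q)$ over $r$. This coset contains at most $M^{1/2}$ points of $\calH_{q,d}$. By Cauchy's inequality, they receive mass $O(\varrho M^{-1/4})$ on average. Thus $\dbP'(\text{$a$-light})\ll\tau^2+\epsilon_q$.

Now consider a state with summary $(d,\bet^*)$, where $q\nmid d$, and combined lift $(\bet^*,x^*,t^*)$. The $q$-lifts of this last point correspond to the cosets $\bet'+H_q$ with $T_{q,\lfloor qx^*\rfloor}\bet'=\bet^*$. Choose one maximising $\rho_d(\bet'+H_q)$, and let $c_q$ be its image under $\sfS_d$. On all other states, define $c_q$ arbitrarily.

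If $\bet$ is $a$-light for no $a<k$, then at most $M^{k-1}\le q^{1/2}$ cosets of $H_q$ in $\bet+H_{q^k}$ have mass as large as that of $\bet+H_q$. By Lemma \ref{l2.1}, the rule applied to $\sfT_q\sfT_gz$ then selects $\bet+H_q$ for all but a proportion $kq^{-1/2}$ of the residues $r$. When it does so, it returns $\sfT_g[q]\omega$. The total measure of failure is thus $O(\tau^2+\epsilon_q)$, and Markov's inequality completes the proof.
\end{proof}

We next replace $c_p$ by a random choice that varies very slowly. The gain of the factor $\Lambda$ below is what drives the iteration.

\begin{lemma}\label{l6.3}
Given any rule $c_p$, there are probability measures $\grp_p(z)$ on the $p$-lifts of $\omega$ such that, for every state $z$,
\begin{equation}\label{6.2}
\E_{\gamma\in\calM_p}\grh\bigl(\sfT_\gamma\grp_p(z),\grp_p(\sfT_\gamma z)\bigr)\ll\frac{(\log N)^2}{N\Lambda}.
\end{equation}
Moreover, $\grp_p(z)$ is the point mass at $\xi$ whenever $\dbP(c_p(\sfT_gz)\ne\sfT_g\xi)\le\tau$, where $g$ is a random product of intensity $2N$ from $\calM_p$.
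\end{lemma}

\begin{proof}
Put $L=\log(1/\tau)$, so that $L\le N$. We consider functions of a state together with a set of $p$-lifts, both being moved by $\sfT_\gamma$. Let $A$ denote the average over $\sfT_\gamma$ with $\gamma\in\calM_p$, and let $\calS=\exp(N(A-1))$ be the average over random products of intensity $N$.

Suppose that $\Phi>0$ and $\sup\Phi\le2\tau^{-1}\inf\Phi$. Fix the argument $z$, and put $\rho_\gamma=\calS\Phi(\sfT_\gamma z)/\calS\Phi(z)$. We claim that, with $\varphi(\rho)=\rho\log\rho-\rho+1$, one has
\begin{equation}\label{6.3}
\E_\gamma\varphi(\rho_\gamma)\le2L/N.
\end{equation}
To see this, put $\Psi=\Phi(\sfT_gz)/\calS\Phi(z)$, and let $Y$ be the sum of $\log\rho_\gamma$ over the factors $\gamma$ of $g$. The Poisson law gives $\E\Psi Y=N\E_\gamma\rho_\gamma\log\rho_\gamma$ and $\log\E\exp Y=N\E_\gamma(\rho_\gamma-1)$. By the entropy inequality, their difference is at most $\E\Psi\log\Psi\le2L$. This proves \eqref{6.3}. As $\varphi(4)>2$, convexity then gives $A\calS\Phi\le4\calS\Phi$.

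For a lift $\xi$ and a set $B$ of lifts, define
$$h(\xi)=\calS(\tau+1_{c_p\ne\xi}),\qquad u(B)=\min\bigl\{\tfrac12,\min_{\xi\in B}h(\xi)\bigr\},\qquad H(B)=\calS(1/u(B)).$$
Since $Ah\le4h$, we have $Au\le4u$. Concavity of the harmonic mean gives $A(1/H)\le1/\calS(1/Au)\le4/H$. The ratios $\rho_\gamma$ formed with $\Phi=1/u(B)$ therefore satisfy $\E_\gamma\rho_\gamma^{-1}\le4$, as well as \eqref{6.3}. Since $(\log\rho)^2\ll(\log N)^2\varphi(\rho)+(N\rho)^{-1}$, the score $s(B)=\log(H(B)/H(B^c))$ changes under $\sfT_\gamma$ by an amount $\delta_\gamma(B)$ satisfying
\begin{equation}\label{6.4}
\E_\gamma\delta_\gamma(B)^2\ll L(\log N)^2/N.
\end{equation}

At most one $\xi$ has $h(\xi)<\frac12$, and so $H(B)-2$ is a non-negative additive function of $B$. In particular, $s$ is increasing. Also $s(B^c)=-s(B)$. Hence the weight
$$\chi(\xi)=\min\{1,\,2L^{-1}(s(\{\xi\})-1)_+\}$$
is non-zero for at most one $\xi$. Let $\grp_p(z)$ select this lift with probability $\sin^2(\frac\pi2\chi(\xi))$, and otherwise select a uniformly random lift.

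If $s(\{\xi_0\})\ge-1$ for some $\xi_0$, put $B=\{\xi_0\}$. If not, each lift carries less than a third of the mass of $H-2$, and we may choose $B$ with $|s(B)|\le\log2$. In either case, every lift other than $\xi_0$ has weight zero at $z$, and has score at most $1+|\delta_\gamma(B)|$ at $\sfT_\gamma z$. The total change in the weights is therefore $O(|\delta_\gamma(B)|/L)$, and the quantity $\grh$ in \eqref{6.2} is $O(\delta_\gamma(B)^2/L^2)$. Thus \eqref{6.2} follows from \eqref{6.4}.

Finally, the condition on $\xi$ in the statement gives $\calS h(\xi)\le2\tau$. Then $H(\{\xi\})\ge1/(2\tau)$ by convexity, while $H(\{\xi\}^c)\le2+\tau^{-1}\calS1_{h(\xi)\ge1/2}\le6$. Hence $s(\{\xi\})\ge L-3$, and $\chi(\xi)=1$.
\end{proof}

\section{The iterative process}
In this section we suppose that the measures $\lambda_a$ satisfy the following conditions, and derive a contradiction.
\begin{enumerate}
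\item[(H1)] One has $\|\sfT_{q^a}\lambda_0-\lambda_a\|\ll\Lambda^{-1/3}$ for $q\in\calP$ and $1\le a<k$.
\item[(H2)] The measure $\lambda_1$ is supported where $X|F_X(\alp)|^2\ge P^{9C_1\Lambda}$.
\item[(H3)] For $Z\subseteq\dbT^k$, one has $\lambda_1(\alp\in Z)\le X^{1/15}(\mes Z)^{1/2}$.
\end{enumerate}

\begin{lemma}\label{l7.1}
Let $(\mu_a)$ be an $(N,\Delta)$-tower on states of length $l$, and suppose that $1\le n\ll N$. Then there are measures $\mu_a'$ on states of length $l+n$, with the same masses, which satisfy {\rm(T1)}, and {\rm(T2)} with $\Delta+O(\Lambda^{-1/3})$ in place of $\Delta$. Outside a set of $\mu_1'$-measure $O(\Delta)$, every state has an $n$-summary with $\bet\in\grB_d$.
\end{lemma}

\begin{proof}
Take the rules of Lemma \ref{l6.2}, and smooth them by Lemma \ref{l6.3}. Given $y$, choose $t$ uniformly, append $n$ independent pairs $(p,\xi)$ with $p$ uniform in $\calP$ and $\xi$ drawn from $\grp_p(y,t)$, and then forget $t$. Denote the resulting law by $\calK_n(y)$, and put $\mu_a'=\calK_n\mu_a$. Then (T1) is clear, and (T2) will follow from the estimate
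\begin{equation}\label{7.1}
\E_{\gamma\in\calM}\E_{0\le r<\gamma}\|\sfT_{\gamma,r}\calK_n(y)-\calK_n(\sfT_{\gamma,r}y)\|\ll\Lambda^{-1/3},
\end{equation}
valid for every $y$.

To prove \eqref{7.1}, note that the appended data have entropy $O(n\Lambda)$, whereas the residues of $t$ modulo $q^k$ are independent as $q$ varies. Their mutual information with the data is thus $O(n\Lambda/|\calP|)$ on average. By Pinsker's inequality, conditioning on $t\equiv r\pmod\gamma$ changes $\calK_n(y)$ by $O(P^{-1/4})$ on average. After this conditioning, $(t-r)/\gamma$ is uniform. It remains to compare, for each $z=(y,t)$, the $n$ pairs drawn at $z$ and moved by $\sfT_\gamma$ with those drawn at $\sfT_\gamma z$. By \eqref{6.2} and \eqref{5.1}, the average of $\grh$ for these two laws is
$$\ll n\Bigl(\frac{(\log N)^2}{N\Lambda}+\frac1{|\calP|}\Bigr)\ll\Lambda^{-2/3}.$$
This proves \eqref{7.1}.

Now fix one of the $n$ new positions, and condition on its prime being $q$. We make three changes to $\mu_1'$, each of total variation $O(\Delta)$ on average over $q$. First, by (T2), we replace $\mu_1$ by the law of $\sfT_qz$, with $z$ taken according to $\mu_0$. Next, by Lemmata \ref{l6.2} and \ref{l6.3}, we replace the lift in the chosen position by $[q]\omega$. Finally, by \eqref{7.1} with $n-1$ in place of $n$, we draw the other pairs from $\calK_{n-1}(y)$ before applying $\sfT_q$.

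Suppose that the new primes are distinct, as they are with probability $1-O(n^2/|\calP|)$. In the last law, let $\widetilde\omega$ be the $(d/q)$-lift of $\omega$ formed by the other pairs. The combined $d$-lift of $\sfT_q\omega$ is then $[q]\widetilde\omega=(\bet,x',t')$. Here $t'$ modulo $q$ is uniform, and is independent of $\bet$ and of $t'$ modulo $d/q$. If $r$ is the residue of $t'$ modulo $d$, the law of $(\bet,r)$ is therefore invariant under $r\mapsto r+d/q$.

For each tuple of distinct new primes, let $v(\bet,r)^2$ be the density of $(\bet,r)$ under $\mu_1'$, with $v\ge0$. We have shown that the integral of $\frac1n\sum_{q|d}|v-E_qv|^2$, over all tuples, $\bet$ and $r$, is $O(\Delta)$. By Markov's inequality and (H2), the hypotheses of Lemma \ref{l5.3} hold for $v(\bet,\cdot)$ outside a set of $\mu_1'$-measure $O(\Delta)$.
\end{proof}

\begin{lemma}\label{l7.2}
Suppose that $(\mu_a)$ satisfies {\rm(T1)} and {\rm(T2)}, that $n\le16C_1N$, and that the sets $\calG_d$ have width at most $P^{-8C_1N}$. Then there is an $(N,\Delta+1/N)$-tower $(\mu_a')$ in which $\|\mu_1'\|$ is at least the $\mu_1$-measure of the states having an $n$-summary with $\bet\in\calG_d$.
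\end{lemma}

\begin{proof}
Put $\chi=N^{-1}\sum_{0\le j<N}1_{\calG_d^{[j]}}(\bet)$ on states having an $n$-summary, and $\chi=0$ elsewhere. Each $\sfT_\gamma$ changes $\chi$ by at most $1/N$. By \eqref{6.1}, we may take $\mu_a'=\chi\mu_a$.
\end{proof}

\begin{lemma}\label{l7.3}
When $C_*$ is large enough, the conditions {\rm(H1)--(H3)} cannot all hold.
\end{lemma}

\begin{proof}
Put $N_i=2^i\lceil\Lambda\rceil$ and $n_i=32C_1N_i$. By Parseval's identity, the set in (H2) has width at most $2P^{-9C_1\Lambda}$. Lemma \ref{l7.2}, with $l=n=0$, gives an $(N_0,\Delta_0)$-tower with $\Delta_0\ll\Lambda^{-1/3}$ and $\|\mu_1\|=1$.

We use the following consequence of (T1) and (H3). If $\mes\mathfrak D_d\le d^{-\kappa}X^{-1/6}$ for every $d$, then the states whose summary has $\bet\in\mathfrak D_d$ have $\mu_1$-measure at most $X^{-1/60}$. Indeed, for fixed $x$ and $d$, their points $\alp$ lie in $S_{d,\lfloor dx\rfloor}\mathfrak D_d$, which has measure at most $X^{-1/6}$. Here we use that $x$ is uniform and independent of $\alp$ under $\lambda_1$, a property which we include in (H3).

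Suppose that we have an $(N_i,\Delta_i)$-tower, and that $(2P)^{n_i}\le X^\eta$. Apply Lemma \ref{l7.1} with $n=n_i$. By Lemma \ref{l5.4} and the last remark, outside measure $O(\Delta_i)$ the new summaries lie in sets of width at most $P^{-n_i/2}=P^{-8C_1N_{i+1}}$. Lemma \ref{l7.2} now gives an $(N_{i+1},\Delta_{i+1})$-tower, with $\Delta_{i+1}=\Delta_i+O(\Lambda^{-1/3})$, in which $\|\mu_1\|$ has fallen by $O(\Delta_i)$.

After $i\ll\log\log X$ steps we have $(2P)^{n_i}>X^\eta$, so that $N_i\gg(\log X)/\Lambda$. We may then apply Lemma \ref{l7.1} with $n=\lceil2C_0(\log X)/\Lambda\rceil$. By \eqref{5.1}, the states with $\bet\in\grB_d$ have $\mu_1'$-measure at least
$$1-O\bigl((\log\log X)^2\Lambda^{-1/3}\bigr)\ge\tfrac12.$$
But Lemma \ref{l5.4} and the remark above show that this measure is at most $X^{-1/60}$.
\end{proof}

\section{The proof of Theorems \ref{t1} and \ref{t2}}
We return to the notation of \S4, now with $\calA\ll1$, and put $c_0=1/(30m)$.

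\begin{lemma}\label{l8.1}
There are positive numbers $c$ and $C$ such that, if $Y$ is large and $K=b^2Y$ satisfies $\exp(C(\log\log Y)^{12})\le K\le Y^{c_0}$, then $V(Y)\le\exp(-c(\log K)^{1/6})$.
\end{lemma}

\begin{proof}
Let $c_1>0$ be small. By Chebyshev's bounds and the box principle, there is a number $P=\exp\Lambda$, with $\Lambda=c_1(\log K)^{1/2}+O(1)$, such that the set $\calP$ of primes in $[P,P+P^{1-1/(10k)}]$ has at least $P^{1-1/(9k)}$ elements. Suppose that $V(Y)\ge\exp(-\Lambda^{1/3})$. For $0\le j\le\Lambda$, put $Y_j=\lfloor Y/P^j\rfloor$ and $V_j=V(Y_j)$. Then $b^2Y_j\ge K^{1/2}$.

Lemma \ref{l4.1} and \eqref{4.3} give $V_{j+1}\ge V_j-O(P^{-c_2})$ for some $c_2>0$. Hence $\exp(-\Lambda^{1/3})\ll V_j\ll1$ throughout. The numbers $\log(V_{j+1}/V_j)$ are at least $-P^{-c_2/2}$, and their sum is $O(\Lambda^{1/3})$. There is therefore an index $i$ such that they are $O(\Lambda^{-2/3})$ for $i\le j<i+k-1$.

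Put $\lambda_a=\nu_{Y_{i+a}}/V_{i+a}$ and $X=Y_{i+1}$. Then $X\ge Y^{1/2}$, and \eqref{5.1} holds when $C$ is large. Lemma \ref{l4.1} and \eqref{4.3} show that $\|\sfT_q\lambda_a-\lambda_{a+1}\|\ll\Lambda^{-1/3}$ for every $q\in\calP$, and (H1) follows. When $c_1$ is small we have $K^{1/2}\ge P^{9C_1\Lambda}$, which gives (H2). Under $\lambda_1$, the coordinate $x$ is uniform and independent of $\alp$. By \eqref{4.1}, the density of $\lambda_1$ has $L^2$ norm $O(V_{i+1}^{-1}K^{m/2})$. This is at most $K^m\le X^{1/15}$, which gives (H3). We have contradicted Lemma \ref{l7.3}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{t2}]
We may suppose that $X$ is an integer, so that $|f_k(\alp;X)|=X|F_X(T_{1,1}\alp)|$. Then \eqref{1.1} is Lemma \ref{l4.2}. Put $b=\frac12\lambda X^{-1/2}$, $K=b^2X$ and $Q=b^{-2}$, so that $\mathcal L(\lambda)\le K^{-m}V(X)$. If $K\le Q^{c_0}$, then \eqref{1.2} follows from Lemma \ref{l8.1}. If $Q$ is bounded, it follows from \eqref{1.1}. In the remaining case we apply \eqref{4.2} with $K_1=Q^{c_0}$. The new length satisfies $Q\le X'\le Q^2$ and $Q^{c_0/2}\le b^2X'\le Q^{c_0}$, so that Lemma \ref{l8.1} applies to it. Hence $V(X)\ll\exp(-c(\log Q)^{1/6})$ for some $c>0$, as required.
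\end{proof}

\begin{proof}[The proof of Theorem \ref{t1}]
A dyadic dissection gives
$$J_{m,k}(X)\ll X^m\Bigl(1+\sum_{1\le2^j\le X^{1/2}}2^{j\sigma}\mathcal L(2^j)\Bigr).$$
By \eqref{1.1}, each term of the sum is $O(1)$. By \eqref{1.2}, the terms with $j\ge2C(\log\log X)^{12}$ contribute $O(1)$ in total. The theorem follows.
\end{proof}

\end{document}
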